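\documentclass{article}
\usepackage{amsmath}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\Cos}{\mathrm{Cos}}

\begin{document}

\begin{center}
{\Large Minimal time control of parabolic cascades by one controller acting away from a smooth coupling}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip

{\small \noindent Abstract. We study two heat equations in cascade, in a bounded domain of dimension at least two, with one controller whose support does not meet that of the coupling. Null controllability of such systems was known under the geometric control condition or in product geometries. We prove it in every time, without either restriction, when the coupling is a nonnegative bump function of Gevrey class, carried by a region of arbitrary size and shape which does not separate the domain. As a consequence, for every bound on the controller, the minimal time problem has a unique solution, which is bang-bang and satisfies the maximum principle. The proof rests on a Hautus test in which the spectral parameter is an operator. Boundary controllers and cascades of any length are treated in the examples.}

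\section{Problem presentation}

Our aim is to control a parabolic system by a single controller, placed in a region where the equations do not interact. Let $\Omega\subset\mathbb{R}^n$, $n\geq2$, be a bounded connected open set with smooth boundary, $\omega$ a nonempty open subset of $\Omega$, and $a\in L^\infty(\Omega)$ a real function. We consider
\begin{equation}\label{sys}
\begin{aligned}
&y_t-\Delta y=1_\omega u,\quad z_t-\Delta z=a(x)y &&\mbox{in }(0,\infty)\times\Omega,\\
&y=z=0 &&\mbox{on }(0,\infty)\times\partial\Omega,
\end{aligned}
\end{equation}
with the state $Y=(y,z)$ starting from $Y_0\in L^2(\Omega)^2$. Given $\rho>0$ and a closed subspace $\mathcal{S}$ of the state space, such as $\{0\}$ or the manifold $\{z=0\}$, the minimal time problem is
\begin{equation}
\mbox{Minimize }\{T>0;\ \|u(t)\|_{L^2(\omega)}\leq\rho\mbox{ a.e.},\ Y(T)\in\mathcal{S}\}.\tag{$\mathcal{P}$}
\end{equation}

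The study of such problems goes back to Fattorini \cite{Fa}; see \cite{WWXZ} for the present theory. Marinoschi \cite{Ma} proved a maximum principle for controllers having fewer components than the state, with applications to sliding modes in reaction-diffusion systems. For these controllers the action is distributed over the whole domain, $\rho$ is large, and the existence of an admissible control is a hypothesis. When the controller is localized, this hypothesis becomes the main difficulty, and the solution of $(\mathcal{P})$ rests on the null controllability of (\ref{sys}).

If $a$ is bounded away from zero, with a fixed sign, in an open part of $\omega$, null controllability follows from Carleman estimates \cite{dT,GT}. The situation is much less understood when $\omega$ and the support of $a$ are disjoint (see the survey \cite{Sur}). For nonnegative couplings, approximate controllability is due to Kavian and de Teresa \cite{KT}, and null controllability for $n=1$ to Rosier and de Teresa \cite{RT}. If $a$ changes sign, a positive minimal time of controllability may appear even for $n=1$ \cite{ABGT}; see also \cite{LPT}. For $n\geq2$, the closest results are those of Alabau-Boussouira and L\'eautaud \cite{AL} and of Alabau-Boussouira \cite{Al}. They are deduced from wave systems, and require both the control region and the coupling region to satisfy the geometric control condition, that is, to meet every ray of geometric optics. The method of moments reaches coupled systems in cylinders, for operators with a tensor structure \cite{BBGO,ABGMT}. It has remained an open question whether these restrictions can be removed.

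We remove them for smooth bump functions. Let $O=\{d>0\}$ be a region compactly contained in $\Omega$, such that $\Omega\setminus\overline{O}$ is connected and meets $\omega$, and let
\begin{equation*}
a=b\exp(-d^{-\alpha})\mbox{ in }O,\qquad a=0\mbox{ outside }O.
\end{equation*}
Here $\alpha>0$, $d$ is a defining function of $O$, $b\geq0$ is positive on $\partial O$, and $d,b$ belong to some Gevrey class. We prove that \emph{(\ref{sys}) is null controllable in every time $T>0$}. The sets $O$ and $\omega$ may be arbitrarily small, and no convexity, symmetry or condition on rays is imposed on $O$, $\omega$ or $\Omega$. As far as we know, no result of this kind is in the literature. We do not settle the question for all nonnegative couplings; the limit of the method is shown in Remark 6.3.

Let us describe the argument. If the observed component of a dual state $(\varphi,\psi)$ vanishes in $\omega$, then it vanishes around $O$, and so the source $a\psi$ does not radiate. At a real frequency $k$ this forces $\int a|\psi|^2dx=0$. This is the positivity behind \cite{KT}, known in scattering theory as the absence of real transmission eigenvalues in the Born approximation \cite{CPS}. For $n\geq2$ the spectrum is too dense for this fact to be used one frequency at a time. We show that it survives, quantitatively, when $k$ is replaced by an \emph{arbitrary operator} at distance of order $k^\sigma$ from $k$, for a small $\sigma>0$. Taking a shift for this operator, we observe a whole window of frequencies at once.

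Several tools are borrowed. The splitting into a boundary layer and an interior part is in the spirit of Vodev's work on transmission eigenvalues \cite{Vo}, and in the interior we use an operator version of complex scaling \cite{AC}. The passage to the parabolic problem uses transmutation \cite{Mi1} and a telescoping series \cite{Mi2}. Hautus tests with a scalar parameter were studied for parabolic equations by Duyckaerts and Miller \cite{DM}.

Section 2 lists the hypotheses. The central estimate is Theorem 3.4, in Section 3. Section 4 gives a criterion of observability for evolution equations in Hilbert spaces. Null controllability is proved in Theorem 5.2, and $(\mathcal{P})$ is solved in Theorem 5.3. Section 6 contains examples, and the Appendix states the known results that we use.

\section{Functional framework and basic hypotheses}

\paragraph{Functional framework.}
Let $A=-\Delta$, with $D(A)=H^2(\Omega)\cap H_0^1(\Omega)$, and set $H=L^2(\Omega)^2$, $U=L^2(\omega)$,
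\begin{equation*}
Bu=(1_\omega u,0),\qquad \A(\varphi,\psi)=(A\varphi-a\psi,A\psi),\qquad D(\A)=D(A)^2.
\end{equation*}
Then (\ref{sys}) reads $Y'+\A^*Y=Bu$. After time reversal, the dual system is $w'+\A w=0$, observed through $B^*(\varphi,\psi)=\varphi|_\omega$. In the estimates for the dual system the spaces are complexified.

\paragraph{Notation.}
A function $f$ is \emph{Gevrey of order} $\gamma$ if on each compact set $|\partial^\beta f|\leq C^{|\beta|+1}(\beta!)^\gamma$ for all $\beta$. The letters $C,c$ stand for positive constants which need not be the same at each occurrence, and $\|\cdot\|$ without an index is the $L^2$ norm or the natural norm of the space at hand.

\paragraph{Hypotheses $(a_1)-(a_3)$.}\

\smallskip

$(a_1)$ The function $d:\Omega\to\mathbb{R}$ is Gevrey of some order $\gamma>1$, the set $O=\{d>0\}$ is not empty, $\nabla d\neq0$ on $\{d=0\}$, and $\{d\geq-r_0\}$ is compact for some $r_0>0$.

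\smallskip

$(a_2)$ In $O$ we have $a=b\exp(-d^{-\alpha})$, where $\alpha>0$, $b$ is Gevrey of order $\gamma$ near $\overline{O}$, $b\geq0$ in $O$ and $b>0$ on $\partial O$.

\smallskip

$(a_3)$ $a=0$ in a connected open set $G\subset\Omega$ which meets $\omega$ and contains $\{-r_0\leq d<0\}$.

\medskip

The coupling may vanish in parts of $O$, and outside $O\cup G$ it is an arbitrary bounded function, of any sign. The hypotheses persist when $r_0$ is decreased. So we assume that $\nabla d\neq0$ on $\{|d|\leq r_0\}$ and $b\geq c$ on $\{0\leq d\leq r_0\}$.

\section{The estimate around the coupling region}

We fix
\begin{equation*}
\varepsilon=\frac{\min(\alpha,1)}{4(1+\alpha)},\qquad \sigma=\frac{\varepsilon}{8\gamma},\qquad \phi(r)=\frac12r^{-\alpha},
\end{equation*}
and for a large parameter $k$ we set $\kappa=k^\sigma$, $q=\lfloor\kappa^2\rfloor$, $\delta=k^{-(1-\varepsilon)/(1+\alpha)}$. Then
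\begin{equation}\label{par}
\delta^{-\alpha-1}=k^{1-\varepsilon},\quad \delta^{-\alpha}\geq k^{3\varepsilon},\quad k^{3\varepsilon}\leq\delta^{-1}\leq k^{1-4\varepsilon},\quad q\leq k^{\varepsilon/4}.
\end{equation}
In this section functions take values in a separable complex Hilbert space $\HH$, with norm $|\cdot|$ and scalar product $\langle\cdot,\cdot\rangle$, and
\begin{equation}\label{P}
P=\Delta+k^2Z,\qquad Z\in L(\HH),\qquad \|Z-I\|\leq\kappa/k.
\end{equation}
The operator $Z$ need not be normal. All statements are for $k\geq k_0$, and neither $k_0$ nor the constants depend on $\HH$ or $Z$.

A function of the real variable $r$ is identified with its composition with $d$. Thus $a=be^{-2\phi}$ in $O$. Cutoff functions are smooth functions of $d$ with values in $[0,1]$, whose $j$-th derivative is $O(l^{-j})$ on a transition interval of length $l$. We write $\|u\|_{r,r'}$ for the $L^2$ norm on $\{r<d<r'\}$.

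\subsection{Preliminary inequalities}

Commutators $[\Delta,\zeta]u$ will always be estimated by the Caccioppoli inequality, valid for real, smooth, compactly supported $\zeta$,
\begin{equation}\label{cac}
\|\zeta\nabla u\|\leq C\big(k\|\zeta u\|+\||\nabla\zeta|u\|+k^{-1}\|\zeta Pu\|\big).
\end{equation}
Let $F$ be a real $C^4$ function of $x$, let $u\in H^2$ have compact support, and set $v=e^Fu$, $Sv=\Delta v+(|\nabla F|^2+k^2)v$. Splitting $e^F(\Delta+k^2)e^{-F}$ into its symmetric part $S$ and its antisymmetric part, and computing their commutator, we get the classical inequality
\begin{equation}\label{id}
\begin{aligned}
\|e^F(\Delta+k^2)u\|^2\geq{}&\|Sv\|^2+4\int\sum_{i,j}\partial_{ij}F\,\langle\partial_iv,\partial_jv\rangle dx\\
&+\int\big(4\nabla^2F(\nabla F,\nabla F)-\Delta^2F\big)|v|^2dx.
\end{aligned}
\end{equation}

\noindent\textbf{Lemma 3.1.} \textit{If $u\in H^2(\Omega;\HH)$ has compact support, then}
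\begin{equation*}
k\|u\|\leq C\|(\Delta+k^2)u\|,\qquad \|u\|\leq e^{C\kappa^2}\|Pu\|.
\end{equation*}

\noindent\textbf{Proof.} Take $F=\tau|x|^2/2$, $1\leq\tau\leq k^2$. The right-hand side of (\ref{id}) is at least $\|Sv\|^2+4\tau\|\nabla v\|^2$. Testing $Sv$ by $v$ gives $k^2\|v\|^2\leq k^{-2}\|Sv\|^2+2\|\nabla v\|^2$. Hence $\sqrt{\tau}\,k\|e^Fu\|\leq\|e^F(\Delta+k^2)u\|$. We choose $\tau=1$ for the first inequality. For the second, the choice $\tau=4\kappa^2$ absorbs the term $k^2(Z-I)u$.\hfill$\square$

\medskip

\noindent\textbf{Lemma 3.2.} \textit{There is $C_0\geq1$ with the following property. Let $J\subset(-r_0,r_0)$ be an open interval, $F\in C^4(J)$, $p=|F'|$, and assume}
\begin{equation}\label{W}
p\geq k^{1/2},\qquad F''\geq C_0(p+k^2/p),\qquad C_0(|F'''|+|F^{(4)}|)\leq F''p^2.
\end{equation}
\textit{Then $F''p^2\geq k^{5/2}$ and, for $u\in H^2$ with compact support in $\{d\in J\}$,}
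\begin{equation*}
\|(F'')^{1/2}p\,e^Fu\|\leq C\|e^FPu\|.
\end{equation*}

\noindent\textbf{Proof.} The Hessian of $F(d)$ is $F''\nabla d\otimes\nabla d+F'\nabla^2d$. With $\Theta=p^3+pk^2+F''+|F'''|+|F^{(4)}|$, the two integrals in (\ref{id}) add up to at least
\begin{equation*}
c\int F''p^2|v|^2dx-C\int p|\nabla v|^2dx-C\int\Theta|v|^2dx.
\end{equation*}
Testing $Sv$ by $pv$ gives $C\int p|\nabla v|^2dx\leq\|Sv\|^2+C'\int\Theta|v|^2dx$. These constants depend only on $d$, and $\Theta\leq3F''p^2/C_0$ by (\ref{W}). For $C_0$ large we obtain the assertion with $Z=I$. The remaining term is absorbed, because $k^2\|Z-I\|\leq k\kappa=o(k^{5/4})$.\hfill$\square$

\medskip

The same $C_0$ serves if $r_0$ is decreased. Next we define dilations by an operator. Let $X=x\cdot\nabla$, so that $X^ju(x)=\partial_\mu^j[u(e^\mu x)]_{\mu=0}$.

\medskip

\noindent\textbf{Lemma 3.3.} \textit{Let $E_1,Z_1\in L(\HH)$, $\|E_1\|\leq\kappa/k$, $\|Z_1\|\leq2$, and $5\delta/8\leq r<r'\leq\infty$. If $\Delta u+k^2Z_1u=0$ in $\{d>r-\delta/8\}$, then the series $e^{E_1X}u=\sum_jE_1^jX^ju/j!$ converges in $\{d>r\}$, and}
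\begin{equation*}
\|e^{-\phi}e^{E_1X}u\|_{r,r'}+\|e^{-\phi}\nabla e^{E_1X}u\|_{r,r'}\leq e^{C\kappa}\|e^{-\phi}u\|_{r-\delta/8,\,r'+\delta/8}.
\end{equation*}
\textit{Moreover, $e^{-E_1X}e^{E_1X}u=u$. If $E_1$ commutes with $Z_1$, then $e^{E_1X}u$ solves the equation of $u$ with $Z_1$ replaced by $e^{2E_1}Z_1$.}

\medskip

\noindent\textbf{Proof.} Let $d(x)>r$ and $\varrho=C'\kappa/k$, with $C'$ a large constant. Since $\varrho\delta^{-\alpha-1}\to0$, the oscillations of $d$ and $\phi$ on the ball $B(x,\varrho)$ are $o(\delta)$ and $o(1)$. The function $\cosh(sk\sqrt{Z_1})u$, defined by its power series in $Z_1$, is harmonic in $B(x,\varrho)\times(-\varrho,\varrho)$. By the interior estimates for harmonic functions, $u$ extends holomorphically to the complex ball of center $x$ and radius $c\varrho$, where $c$ depends only on $n$, and there it is bounded by
\begin{equation*}
M(x)=e^{C\kappa}\Big(\varrho^{-n}\int_{B(x,\varrho)}|u|^2\Big)^{1/2}.
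\end{equation*}
For $C'$ large, this complex ball contains $e^\mu x'$ whenever $|x'-x|\leq c\varrho/4$ and $|\mu|\leq4\kappa/k$. Cauchy's inequality in $\mu$ gives $|X^ju(x')|\leq j!\,(k/4\kappa)^jM(x)$. So the series converges uniformly for such $x'$, and its sum is bounded by $2M(x)$. The estimate follows by Cauchy's inequality in $x'$ and Fubini's theorem, because $k\leq e^\kappa$. The last two assertions follow by rearranging absolutely convergent series, using $\Delta X^j=(X+2)^j\Delta$.\hfill$\square$

\subsection{The local estimate}

\noindent\textbf{Theorem 3.4.} \textit{Assume $(a_1)$, $(a_2)$, and $a=0$ in $\{-r_0<d<0\}$, with $r_0$ small enough. There are $k_0,C_*,c_*>0$ such that, if $k\geq k_0$, $k\leq N\leq k^2$, and $\Phi,\Psi$ are $H^2$ solutions of}
\begin{equation}\label{loc}
P\Psi=0,\qquad P\Phi=-a\Psi\qquad\mbox{\textit{in} }\{d>-r_0\},
\end{equation}
\textit{then}
\begin{equation}\label{main}
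\|e^{-\phi}\Psi\|_{0,\infty}\leq e^{C_*N}\|\Phi\|_{-r_0,-r_0/4}+e^{-c_*N}\|\Psi\|_{-r_0,\infty}.
\end{equation}

\noindent\textbf{Proof.} The constants are chosen in the following order. First comes $\lambda\geq2C_0+3$, which depends only on $C_0$ and $\alpha$ and is specified in Step 2. Then we take $r_0\leq1/\lambda$ and $c_*=(1-e^{-\lambda r_0/2})/2$, then $C_*$ large, and finally $k_0$. If (\ref{main}) fails, we may assume by homogeneity that
\begin{equation}\label{norm}
\|e^{-\phi}\Psi\|_{0,\infty}=1,\quad\|\Phi\|_{-r_0,-r_0/4}\leq e^{-C_*N},\quad\|\Psi\|_{-r_0,\infty}\leq e^{c_*N}.
\end{equation}
We shall prove that the first norm is smaller than $1$.

\smallskip

\textit{Step 1. Growth of $\Psi$ across $\partial O$.} Let $\delta_0=N^{-1/(1+\alpha)}\leq\delta$, so that $\delta_0^{-\alpha}=N\delta_0\geq k^{4\varepsilon}$. The weight $F_0(r)=N(e^{\lambda r}-1)$ satisfies (\ref{W}) on $(-r_0,3\delta_0)$. We apply Lemma 3.2 to $\zeta\Psi$, where $\zeta=1$ on $[-r_0/2,\delta_0]$ and $\zeta$ is supported in $(-3r_0/4,2\delta_0)$. In the exterior transition region $F_0\leq-2c_*N$. In the interior one $F_0\leq CN\delta_0$, while $\|\Psi\|_{\delta_0/2,3\delta_0}\leq e^{\phi(\delta_0/2)}\leq e^{CN\delta_0}$. Therefore
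\begin{equation}\label{s1}
\|e^{F_0}\Psi\|_{-r_0/2,\delta_0}\leq e^{C_1N\delta_0}
\end{equation}
for some constant $C_1$. We fix $\delta_1=c_1\delta_0$, with a constant $c_1\in(0,1)$ so small that
\begin{equation}\label{d1}
\phi(\delta_1)\geq(C_1+1)N\delta_0,\qquad p_1:=|\phi'(\delta_1)|\geq\lambda N.
\end{equation}

\smallskip

\textit{Step 2. A convex weight below $\phi$.} Fix smooth functions $\xi_1,\xi_2,\xi_3$ on $\mathbb{R}$ as follows. The first has values in $[1/2,1]$, and equals $1$ for $t\leq8$ and $1/2$ for $t\geq9$. The second is positive, $\xi_2(t)\geq|t|$, with equality for $|t|\geq1$. The third has values in $[0,1]$, and equals $1$ for $t\leq-1$ and $0$ for $t\geq0$. Define $F$ by
\begin{equation*}
F=\phi\mbox{ on }[\delta_1,8\delta],\qquad F''(r)=\xi_1(r/\delta)\,\phi''\big(\delta_1\xi_2(r/\delta_1)\big)+\lambda p_1e^{-\lambda r}\xi_3(r/\delta_1).
\end{equation*}
With $p=-F'$, we have:

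$(i)$ $F\leq\phi$ on $(0,\infty)$, because $F''\leq\phi''$ there.

$(ii)$ On $(-r_0,\delta_1]$, $F''\geq\lambda p_1$ and $p_1\leq p\leq C_\alpha p_1$, where $C_\alpha$ depends only on $\alpha$, since $\lambda r_0\leq1$. In particular, $F\leq CN$.

$(iii)$ For $r\geq\delta_1$, $p\geq|\phi'(9\delta)|/2$. So there is a constant $R\geq11$ such that $F\leq-\delta^{-\alpha}$ for $r\geq(R-2)\delta$. On $[\delta_1,R\delta]$, $p$ and $F''$ are comparable to $r^{-\alpha-1}$ and $r^{-\alpha-2}$, respectively.

$(iv)$ On $(-r_0,R\delta)$, $|F'''|+|F^{(4)}|\leq C\max(r,\delta_1)^{-2}F''$, and $p\max(r,\delta_1)\geq c\delta^{-\alpha}$.

\smallskip

\noindent We take $\lambda\geq2C_0C_\alpha$. Then (\ref{W}) holds on $(-r_0,\delta_1]$, where $p\geq k$. It also holds on $[\delta_1,R\delta)$, where $F''/(p+k^2/p)\geq c\delta^{-1}k^{-2\varepsilon}\to\infty$ by (\ref{par}).

Let $h$ be $q$ times a cutoff function, with $h=q$ for $r\leq4\delta$ and $h=0$ for $r\geq5\delta$. For $1\leq j\leq4$ we have $h^{(j)}=o(\delta^{-\alpha-j})$, so $F+h$ satisfies (\ref{W}) too, and its first two derivatives are comparable to those of $F$.

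By convexity, (\ref{d1}) and $F_0(r)\geq\lambda Nr$, we have $F\geq(C_1+1)N\delta_0-F_0$ for $r\leq\delta_1$. Thus (\ref{s1}) yields
\begin{equation}\label{s2}
\|e^{h-F}\Psi\|_{-r_0/2,\delta_1}\leq e^{q-N\delta_0}\leq1.
\end{equation}

\smallskip

\textit{Step 3. The boundary layer.} Set $\mathcal{N}=\|e^{h-\phi}\Psi\|_{0,\infty}$, which is finite and at least $1$. Lemma 3.1, applied to $\Phi$ cut off in $(-3r_0/4,-r_0/2)$, and (\ref{norm}) give $\|\Phi\|_{0,\infty}\leq e^{C\kappa^2}$.

We apply Lemma 3.2 with the weight $F+h$ to $\zeta\Phi$, where now $\zeta=1$ on $[-r_0/2,(R-2)\delta]$ and $\zeta$ is supported in $(-3r_0/4,(R-1)\delta)$. By $(i)$, the source $a\Psi$ contributes at most $C\mathcal{N}$. The exterior commutator contributes at most $e^{(C-C_*)N}\leq1$, by $(ii)$, if $C_*$ is large. The interior one contributes at most $\exp(C\kappa^2-\delta^{-\alpha})\leq1$, by $(iii)$. Since $F''p^2\geq c\delta^{-1}k^{3(1-\varepsilon)}$ on $[4\delta,7\delta]$, we obtain
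\begin{equation}\label{s3}
\begin{aligned}
\|e^{F+h}\Phi\|_{-r_0/2,8\delta}&\leq Ck^{-5/4}\mathcal{N},\\
\|e^{\phi+h}\Phi\|_{4\delta,7\delta}&\leq C\delta^{1/2}k^{-3(1-\varepsilon)/2}\mathcal{N}.
\end{aligned}
\end{equation}

Let $\chi=e^{2h}\zeta_1$, where $\zeta_1=1$ on $[-r_0/3,6\delta]$ and $\zeta_1$ is supported in $(-r_0/2,7\delta)$. Testing the equation of $\Phi$ by $\chi\Psi$, we find
\begin{equation}\label{pos}
\int\chi a|\Psi|^2dx=-\int\big\langle\Phi,\ [\Delta,\chi]\Psi+k^2\chi(Z^*-Z)\Psi\big\rangle dx.
\end{equation}
By (\ref{s2}) and (\ref{s3}), the term with $Z^*-Z$ is at most $Ck\kappa\,k^{-5/4}\mathcal{N}^2$ in modulus. The commutator is supported in two regions. The region $\{-r_0/2\leq d\leq-r_0/3\}$ contributes at most $1$, by (\ref{norm}). In $\{4\delta\leq d\leq7\delta\}$ we use (\ref{cac}) with a cutoff function times $e^{h-\phi}$, whose logarithmic derivative is $O(k)$ there. This gives
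\begin{equation*}
\|e^{-\phi-h}[\Delta,\chi]\Psi\|_{4\delta,7\delta}\leq Cq\delta^{-1}k\,\mathcal{N}.
\end{equation*}
By (\ref{s3}) and (\ref{par}), this region contributes at most
\begin{equation*}
Cq\delta^{-1/2}k^{-1/2+3\varepsilon/2}\mathcal{N}^2\leq Ck^{-\varepsilon/4}\mathcal{N}^2.
\end{equation*}
So the left-hand side of (\ref{pos}) is at most $1+o(1)\mathcal{N}^2$. On the other hand, $a\geq ce^{-2\phi}$ for $0<d<r_0$, and $h=0$ for $d\geq5\delta$. Hence $\mathcal{N}^2\leq C\int\chi a|\Psi|^2dx+1$. It follows that $\mathcal{N}\leq C$ and, by (\ref{s3}) again,
\begin{equation}\label{layer}
\|e^{-\phi}\Psi\|_{0,4\delta}+\|e^{\phi}\Phi\|_{\delta,4\delta}\leq Ce^{-q}.
\end{equation}

\smallskip

\textit{Step 4. Return to a real frequency.} Let $E=-\frac12\log Z$, so that $\|E\|\leq\kappa/k$. For $0\leq t\leq1$ we define, by Lemma 3.3,
\begin{equation*}
\Psi_t=e^{tEX}\Psi,\qquad W=\Psi_1,\qquad v_t=e^{(t-1)E^*X}W.
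\end{equation*}
The first two are defined in $\{d>5\delta/8\}$ and the last in $\{d>3\delta/4\}$. They satisfy
\begin{equation*}
(\Delta+k^2)W=0,\qquad(\Delta+k^2Z^*)v_0=0,\qquad\Psi_0=\Psi,\qquad v_1=W.
\end{equation*}
By Lemma 3.3, (\ref{norm}) and (\ref{layer}),
\begin{equation}\label{s4}
\begin{aligned}
&\|e^{-\phi}\Psi_t\|_{\delta,\infty}+\|e^{-\phi}v_t\|_{\delta,\infty}+\|e^{-\phi}\nabla v_t\|_{\delta,\infty}\leq e^{C\kappa},\\
&\|e^{-\phi}W\|_{\delta,2\delta}\leq e^{C\kappa-q}.
\end{aligned}
\end{equation}

Let $\eta=\eta_0(d/\delta)$, where $\eta_0$ is a fixed Gevrey function of order $\gamma$ with values in $[0,1]$, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Set $g=\eta a$. For $r\geq\delta$, Cauchy's inequality on the disc of center $r$ and radius $c\delta^{\alpha+1}$ gives $|\partial_r^je^{-2\phi}|\leq C(C\delta^{-\alpha-1})^jj!\,e^{-2\phi}$. The functions $\mu\mapsto d(e^\mu x)$ and $\mu\mapsto b(e^\mu x)$ are Gevrey of order $\gamma$, uniformly in $x\in\overline{O}$. The formulas of Leibniz and Fa\`a di Bruno therefore yield
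\begin{equation*}
|X^jg|\leq C(Ck^{1-\varepsilon})^j(j!)^\gamma e^{-2\phi}.
\end{equation*}
Since $\kappa(q+1)^{\gamma-1}\leq Ck^{\varepsilon/4}$, we deduce
\begin{equation}\label{gev}
\frac{\|E\|^j}{j!}|X^jg|\leq Ck^{-j\varepsilon/2}e^{-2\phi},\qquad0\leq j\leq q+1.
\end{equation}
We introduce an operator-valued function, supported in $\{d\geq\delta\}$, and an integral:
\begin{equation*}
g_t=e^{ntE}\sum_{j=0}^q\frac{t^j(X^jg)E^j}{j!},\qquad \mathcal{I}(t)=\int\langle g_t\Psi_t,v_t\rangle dx.
\end{equation*}
By (\ref{loc}) and the equation of $v_0$,
\begin{equation*}
\mathcal{I}(0)=-\int\langle P\Phi,\eta v_0\rangle dx=-\int\langle\Phi,[\Delta,\eta]v_0\rangle dx.
\end{equation*}
Thus $|\mathcal{I}(0)|\leq e^{C\kappa-q}$, by (\ref{layer}) and (\ref{s4}). Next, $\partial_t\Psi_t=EX\Psi_t$, $\partial_tv_t=E^*Xv_t$, the operator $g_t$ commutes with $E$, and the adjoint of $X$ is $-X-n$. Hence
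\begin{align*}
\mathcal{I}'(t)&=\int\big\langle(\partial_tg_t-E(X+n)g_t)\Psi_t,v_t\big\rangle dx\\
&=-\frac{t^q}{q!}\int(X^{q+1}g)\big\langle e^{ntE}E^{q+1}\Psi_t,v_t\big\rangle dx.
\end{align*}
By (\ref{s4}) and (\ref{gev}), $|\mathcal{I}'(t)|\leq e^{C\kappa-q}$, and so $|\mathcal{I}(1)|\leq e^{C\kappa-q}$. But $\mathcal{I}(1)=\int\langle g_1W,W\rangle dx$, and $\|g_1-gI\|\leq Ck^{-\varepsilon/2}e^{-2\phi}$ by (\ref{gev}). Consequently,
\begin{equation}\label{s5}
\int\eta a|W|^2dx\leq e^{C\kappa-q}+Ck^{-\varepsilon/2}\|e^{-\phi}W\|^2_{\delta,\infty}.
\end{equation}

The first inequality of Lemma 3.1, applied to $W$ cut off in $(r_0/2,3r_0/4)$, gives $\|W\|_{r_0,\infty}\leq C\|W\|_{r_0/4,r_0}$. Since $a\geq0$ in $O$ and $a\geq ce^{-2\phi}$ for $0<d<r_0$, it follows that
\begin{equation*}
\|e^{-\phi}W\|^2_{2\delta,\infty}\leq C\int\eta a|W|^2dx.
\end{equation*}
Together with (\ref{s4}) and (\ref{s5}), this implies $\|e^{-\phi}W\|^2_{\delta,\infty}\leq e^{C\kappa-q}$. Finally $\Psi=e^{-EX}W$, so Lemma 3.3 and (\ref{layer}) give $\|e^{-\phi}\Psi\|_{0,\infty}\leq e^{C\kappa-q/2}$. As $q=\lfloor\kappa^2\rfloor$, this contradicts (\ref{norm}) for large $k$.\hfill$\square$

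\section{A Hautus test for evolution equations}

In this section $V$ and $U$ are any complex Hilbert spaces, $\A$ is an operator in $V$ with compact resolvent, and $\B\in L(V,U)$. We assume:

\smallskip

$(h_1)$ $-\A$ generates a cosine family with $\|\Cos(s)\|\leq C(1+|s|)^\nu$, for some integer $\nu\geq0$.

\smallskip

$(h_2)$ $\B w\neq0$ for every eigenvector $w$ of $\A$.

\smallskip

$(h_3)$ There are $\sigma\in(0,1/2]$, $k_0$ and $C$ such that, for $k\geq k_0$, every sequence $(w_j)_{j\geq0}\subset D(\A)$ with
\begin{equation}\label{chain}
\A w_j=k^2w_j+k^{1+\sigma}w_{j+1},\qquad\sum_j\|w_j\|^2<\infty,
\end{equation}
satisfies $\|w_0\|^2\leq e^{Ck}\sum_j\|\B w_j\|^2$.

\medskip

\noindent\textbf{Theorem 4.1.} \textit{Assume $(h_1)-(h_3)$ and let $m=4/\sigma-1$. Then every solution of $w'+\A w=0$ satisfies}
\begin{equation}\label{obs}
\|w(T)\|^2\leq e^{C/T^m}\int_0^T\|\B w(t)\|^2dt,\qquad0<T\leq1.
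\end{equation}

\noindent\textbf{Proof.} We use the functional calculus $f[\A]$ recalled in the Appendix. For $v\in V$ and $L\geq1$ let $M_L(v)=\sup_{|s|\leq L}\|\B\,\Cos(s)v\|$. Then
\begin{equation}\label{fil}
\|\B f[\A]v\|\leq\|\hat f\|_{L^1}M_L(v)+C\|v\|\int_{|s|>L}|s|^\nu|\hat f(s)|ds.
\end{equation}

\textit{Step 1. High frequencies.} Let $\gamma'=1+\sigma/4$. Take $\chi$ Gevrey of order $\gamma'$, supported in $[-1,1]$, with $\sum_{l\in\mathbb{Z}}\chi(\cdot-l)=1$. For $l\geq l_0$, with $l_0$ large and fixed, we set
\begin{equation*}
f_l(\xi)=\chi(100|\xi|^{1-\sigma}-l),\qquad100k_l^{1-\sigma}=l,\qquad\kappa_l=k_l^\sigma,
\end{equation*}
\begin{equation*}
f_{l,j}(\xi)=\Big(\frac{\xi^2-k_l^2}{k_l\kappa_l}\Big)^jf_l(\xi),\qquad j\geq0.
\end{equation*}
On the support of $f_l$ we have $\big||\xi|-k_l\big|\leq\kappa_l/20$. The polynomial factor is bounded by $2^{-j}$ on the complex discs $|\xi\mp k_l|\leq\kappa_l/10$. Hence $|f_{l,j}^{(i)}|\leq C2^{-j}(C/\kappa_l)^i(i!)^{\gamma'}$ for all $i$, and
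\begin{equation*}
|\hat f_{l,j}(s)|\leq C2^{-j}\kappa_l\exp(-c|\kappa_ls|^{1/\gamma'}).
\end{equation*}
The sequence $w_j=f_{l,j}[\A]v$ satisfies (\ref{chain}) with $k=k_l$. By $(h_3)$ and (\ref{fil}),
\begin{equation}\label{hi}
\|f_l[\A]v\|\leq e^{Ck_l}\big(M_L(v)+\exp(-c(\kappa_lL)^{1/\gamma'})\|v\|\big).
\end{equation}
Let $K$ be large and $L=K^{1-\sigma/2}$. For $k_l\leq2K$ we have both $\kappa_lL\geq L$ and $\kappa_lL\geq k_l^{1+\sigma/2}/2$. Since $1+\sigma/2>\gamma'$, summation of (\ref{hi}) gives
\begin{equation}\label{his}
\sum_{k_l\leq2K}\|f_l[\A]v\|\leq e^{CK}M_L(v)+o(1)\|v\|,\qquad K\to\infty.
\end{equation}

\textit{Step 2. Low frequencies.} The function $f_*=1-\sum_{l\geq l_0}f_l$ has compact support. Let $g\in C_c^\infty(\mathbb{R})$ be even and equal to $1$ on this support. The operator $g[\A]$ maps $V$ into $D(\A)$, so it is compact. Thus $V_0=\ker(I-g[\A])$ has finite dimension. It is invariant under $\A$ and contains the range of $f_*[\A]$. The vectors $v\in V_0$ with $\B\A^jv=0$ for all $j<\dim V_0$ form an invariant subspace, which is trivial by $(h_2)$. By (\ref{fil}),
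\begin{equation}\label{lo}
\|f_*[\A]v\|\leq C\sum_{j<\dim V_0}\|\B(\xi^{2j}f_*)[\A]v\|\leq CM_L(v)+o(1)\|v\|.
\end{equation}

\textit{Step 3. Return to the parabolic equation.} Let $0<\tau\leq1/2$ and $v=w(\tau)$. The function $R_K=\sum_{k_l>2K}f_l$ is supported in $|\xi|\geq K$, and each of its derivatives is bounded uniformly in $K$. Therefore
\begin{equation*}
\Big\|v-f_*[\A]v-\sum_{k_l\leq2K}f_l[\A]v\Big\|=\|(R_Ke^{-\tau\xi^2})[\A]w(0)\|\leq C\tau^{-1/4}e^{-\tau K^2/2}\|w(0)\|.
\end{equation*}
With (\ref{his}) and (\ref{lo}), we get for $K\geq K_0$
\begin{equation}\label{wave}
\|w(\tau)\|\leq e^{CK}M_L(w(\tau))+C\tau^{-1/4}e^{-\tau K^2/2}\|w(0)\|.
\end{equation}

The function $\B w(t)$ is holomorphic and bounded by $C\|w(0)\|$ in the disc $|t-\tau|<\tau/2$. Set $Q^2=\tau^{-1}\int_0^{2\tau}\|\B w\|^2dt$. By interpolation, $\|\B w(t)\|^2\leq CQ\|w(0)\|$ on $[3\tau/4,5\tau/4]$. The two constants theorem then gives an absolute constant $\theta\in(0,1)$ such that
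\begin{equation*}
\|\B w(t)\|\leq CQ^\theta\|w(0)\|^{1-\theta}\qquad\mbox{for complex }t,\ |t-\tau|\leq\tau/4.
\end{equation*}
We have $\Cos(s)w(\tau)=\sum_js^{2j}w^{(j)}(\tau)/(2j)!$, because this series converges in $D(\A)$ and solves the same second order Cauchy problem. Cauchy's inequalities and $j!/(2j)!\leq1/j!$ imply
\begin{equation*}
M_L(w(\tau))\leq Ce^{4L^2/\tau}Q^\theta\|w(0)\|^{1-\theta}.
\end{equation*}
Take $K=K_0\tau^{-2/\sigma}$, increasing $K_0$ if necessary. Then $K$ and $L^2/\tau$ are at most $\tau K^2=K_0^2\tau^{-m}$. We use (\ref{wave}), Young's inequality and $\|w(2\tau)\|\leq C\|w(\tau)\|$. Renaming $2\tau$ as $\tau$, we obtain a constant $C_1$ such that
\begin{equation}\label{one}
\|w(\tau)\|^2\leq e^{C_1\tau^{-m}}\int_0^\tau\|\B w\|^2dt+e^{-\tau^{-m}}\|w(0)\|^2,\qquad0<\tau\leq1.
\end{equation}

\textit{Step 4. Summation.} Define $\vartheta\in(0,1)$ by $C_1\vartheta^{-m}=C_1+1$. Let $t_i=T\vartheta^i$ and $\beta_i=\exp(-C_1(t_i-t_{i+1})^{-m})$. By (\ref{one}) on $(t_{i+1},t_i)$,
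\begin{equation*}
\beta_i\|w(t_i)\|^2-\beta_{i+1}\|w(t_{i+1})\|^2\leq\int_{t_{i+1}}^{t_i}\|\B w\|^2dt.
\end{equation*}
Since $\beta_i\to0$, the sum over $i\geq0$ gives (\ref{obs}).\hfill$\square$

\section{Null controllability and the maximum principle}

We return to the framework of Section 2 and assume $(a_1)-(a_3)$.

\subsection{Null controllability}

\noindent\textbf{Proposition 5.1.} \textit{Let $P$ be as in (\ref{P}), with $k$ large. If $\Phi,\Psi\in H^2\cap H_0^1(\Omega;\HH)$ satisfy $P\Psi=0$ and $P\Phi=-a\Psi$ in $\Omega$, then}
\begin{equation*}
\|\Phi\|+\|\Psi\|\leq e^{Ck}\|\Phi\|_{L^2(\omega)}.
\end{equation*}

\noindent\textbf{Proof.} We may assume $\omega\subset G$ and $\|\Phi\|+\|\Psi\|=1$. Let $e_1=\|\Phi\|_{L^2(\omega)}$ and $e_2=\|\Psi\|_{L^2(\omega')}$, where $\omega'$ is a ball with closure in $O$.

For each nonempty open set $\omega''\subset\Omega$ and each $u\in H^2\cap H_0^1(\Omega;\HH)$,
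\begin{equation}\label{glob}
\|u\|\leq e^{Ck}\big(\|u\|_{L^2(\omega'')}+\|Pu\|\big).
\end{equation}
Indeed, the spectral projectors of $A$ commute with $P$. The part of $u$ in the spectral subspace $A>4k^2$ has norm at most $k^{-2}\|Pu\|$, and the other part is estimated by (\ref{LR}). Applying (\ref{glob}) to $\Psi$ and to $\Phi$, we get
\begin{equation}\label{e12}
1\leq e^{C_1k}(e_1+e_2).
\end{equation}

The function $\cosh(sk\sqrt{Z})\Phi$ is harmonic in $G\times(-1,1)$. By (\ref{ps}), $\|\Phi\|_{-r_0,-r_0/4}\leq e^{Ck}e_1^\theta$, with $\theta\in(0,1)$. Theorem 3.4 now gives
\begin{equation}\label{e2}
e_2\leq e^{CN}e_1^\theta+Ce^{-c_*N},\qquad k\leq N\leq k^2.
\end{equation}
Taking for $N$ a large fixed multiple of $k$, we deduce from (\ref{e12}) that $e_1\geq e^{-Ck}$.\hfill$\square$

\medskip

\noindent\textbf{Theorem 5.2.} \textit{Assume $(a_1)-(a_3)$. There are $C,m>0$ such that, for $0<T\leq1$, every solution $w=(\varphi,\psi)$ of $w'+\A w=0$ satisfies}
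\begin{equation}\label{obs2}
\|\varphi(T)\|^2+\|\psi(T)\|^2\leq e^{C/T^m}\int_0^T\!\!\int_\omega|\varphi|^2dxdt.
\end{equation}
\textit{Consequently, (\ref{sys}) is null controllable in every time. For $0<T\leq1$ and $Y_0\in H$ there is a controller with $Y(T)=0$ and $\|u\|_{L^2(0,T;U)}\leq e^{C/T^m}\|Y_0\|$.}

\medskip

\noindent\textbf{Proof.} We check the hypotheses of Theorem 4.1 for $V=H$ and $\B=B^*$. The resolvent of $\A$ is compact. As $\A$ is triangular and $A$ is positive definite, Duhamel's formula for the wave equation gives $(h_1)$ with $\nu=1$.

Let $\A(\varphi,\psi)=\lambda(\varphi,\psi)$ with $\varphi=0$ in $\omega$. If $(\varphi,\psi)\neq0$, then $\lambda$ is an eigenvalue of $A$, so it is real. By analyticity, $\varphi=0$ in $G$. Testing $(A-\lambda)\varphi=a\psi$ by $\zeta\psi$, where $\zeta=1$ for $d\geq-r_0/2$ and $\zeta=0$ for $d\leq-3r_0/4$, we get $\int_Oa|\psi|^2dx=0$. So $\psi$ vanishes in an open set, and hence in $\Omega$. Then $(A-\lambda)\varphi=0$, and $\varphi=0$ too. This proves $(h_2)$.

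Finally, let $w_j=(\varphi_j,\psi_j)$ satisfy (\ref{chain}), with the $\sigma$ of Section 3. We take $\HH=\ell^2(\mathbb{N})$, $\Phi=(\varphi_j)$, $\Psi=(\psi_j)$ and
\begin{equation*}
Z(x_j)_{j\geq0}=\Big(x_j+\frac{\kappa}{k}x_{j+1}\Big)_{j\geq0}.
\end{equation*}
By elliptic regularity, $\Phi,\Psi\in H^2\cap H_0^1(\Omega;\HH)$, and (\ref{chain}) means that $P\Psi=0$, $P\Phi=-a\Psi$. So $(h_3)$ follows from Proposition 5.1. This proves (\ref{obs2}), and the last assertion is its dual form.\hfill$\square$

\subsection{Optimality conditions for $(\mathcal{P})$}

Once Theorem 5.2 is available, $(\mathcal{P})$ can be solved by the time shift of Mizel and Seidman \cite{MS} and a duality argument as in \cite{WXZ}.

\medskip

\noindent\textbf{Theorem 5.3.} \textit{Assume $(a_1)-(a_3)$. For every $\rho>0$, every closed subspace $\mathcal{S}\subset H$ and every $Y_0\in H\setminus\mathcal{S}$, problem $(\mathcal{P})$ has a unique solution $(T^*,u^*)$. There is a solution $p\in C([0,T^*);H)$ of $-p'+\A p=0$ such that the zeros of $B^*p$ do not accumulate in $[0,T^*)$, and}
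\begin{equation}\label{pmp}
u^*(t)=-\rho\,\frac{B^*p(t)}{\|B^*p(t)\|_U},\qquad\mbox{\textit{a.e.} }t\in(0,T^*).
\end{equation}
\textit{It is a pointwise limit on $[0,T^*)$ of dual states with final values in $\mathcal{S}^\perp$.}

\medskip

\noindent\textbf{Proof.} By (\ref{obs2}) and \cite[Theorem 1.1]{WZ}, recalled in the Appendix, for each set $E\subset(0,T)$ of positive measure the solutions of $-p'+\A p=0$ on $[0,T]$ satisfy
\begin{equation}\label{meas}
\|p(0)\|\leq C(E,T)\int_E\|B^*p(t)\|dt.
\end{equation}
By duality, every $Y_0$ can be driven to $0$ at time $T$ by a controller supported in $E$, with $\|u\|_{L^\infty(0,T;U)}\leq C(E,T)\|Y_0\|$.

The free solutions of (\ref{sys}) tend to zero, since $\|e^{-t\A^*}\|\leq C(1+t)e^{-ct}$. Waiting until the state is small and then driving it to $0$, we obtain an admissible controller for every $\rho$. A weak-star limit of a minimizing sequence is optimal, and $T^*>0$ because $Y_0\notin\mathcal{S}$.

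Let $u^*$ be optimal, with state $Y^*$. Suppose that $\|u^*(t)\|\leq\rho-\epsilon$ on a set $E\subset(t_0,T^*)$ of positive measure, with $\epsilon,t_0>0$. For $0<\tau<t_0$, the datum $Y_0-Y^*(\tau)$, imposed at time $\tau$, can be driven to $0$ at $T^*$ by a controller $v$ supported in $E$. Its $L^\infty$ norm is at most $C\|Y_0-Y^*(\tau)\|$, with $C$ independent of $\tau$. For small $\tau$, the controller $(u^*+v)(\cdot+\tau)$ is admissible and drives $Y_0$ to $Y^*(T^*)$ in time $T^*-\tau$, which is impossible. So $\|u^*(t)\|=\rho$ a.e. The average of two optimal controllers is optimal, and uniqueness follows from the strict convexity of $U$.

Let $\rho'$ be the supremum of $(Y_0,p(0))_H$ over the dual states with $p(T^*)\in\mathcal{S}^\perp$ and $\int_0^{T^*}\|B^*p\|dt\leq1$. For these states,
\begin{equation*}
(Y_0,p(0))_H=-\int_0^{T^*}(u^*,B^*p)_Udt,
\end{equation*}
so $\rho'\leq\rho$. By the Hahn--Banach theorem, $\mathcal{S}$ is reached at $T^*$ by a controller of $L^\infty$ norm at most $\rho'$. The bang-bang property then gives $\rho'=\rho$.

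Let $p_j$ be a maximizing sequence. By (\ref{meas}), $p_j(t)$ is bounded for each $t<T^*$. The semigroup is compact, so a subsequence converges for all $t<T^*$ to a dual state $p$, with $(Y_0,p(0))_H=\rho$. The functions $\rho\|B^*p_j\|+(u^*,B^*p_j)_U$ are nonnegative and their integrals tend to zero. By Fatou's lemma,
\begin{equation*}
\rho\|B^*p(t)\|+(u^*(t),B^*p(t))_U=0\quad\mbox{a.e.}
\end{equation*}
The function $B^*p$ is analytic for $t<T^*$. It is not identically zero, by (\ref{meas}) and $p(0)\neq0$. This proves (\ref{pmp}).\hfill$\square$

\section{Examples}

\paragraph{Example 1. Bumps of arbitrary shape.}
Let $O$ be a ball of center $x_0$ and radius $R$, with closure in $\Omega$, and let
\begin{equation*}
a(x)=b(x)\exp\Big(-\frac{1}{R^2-|x-x_0|^2}\Big)\mbox{ in }O,\qquad a=0\mbox{ elsewhere},
\end{equation*}
where $b$ is any positive Gevrey function. Theorems 5.2 and 5.3 hold for each open set $\omega\not\subset\overline{O}$, in every domain $\Omega$.

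More generally, let $O$ be any open set with real-analytic boundary, lying on one side of it, such that $\overline{O}\subset\Omega$ and $\Omega\setminus\overline{O}$ is connected. Its signed distance function, truncated by Gevrey cutoffs, satisfies $(a_1)$, and both theorems apply to the corresponding bumps. If $\Omega$ is strictly convex and $\overline{\omega}\subset\Omega$, neither $O$ nor $\omega$ meets the rays gliding along $\partial\Omega$, so both sets violate the geometric control condition.

\paragraph{Example 2. A boundary controller.}
Let $\Gamma$ be a nonempty relatively open subset of $\partial\Omega$. In (\ref{sys}) we remove the term $1_\omega u$ and impose $y=1_\Gamma u$, $z=0$ on the boundary.

\medskip

\noindent\textbf{Proposition 6.1.} \textit{Assume $(a_1)-(a_3)$, where the condition that $G$ meets $\omega$ is replaced by the condition that $G$ contains the intersection of $\Omega$ with a ball centered on $\Gamma$. Then every datum in $H^{-1}(\Omega)^2$ can be driven to zero, in any time $T>0$, by a controller in $L^2((0,T)\times\Gamma)$.}

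\medskip

\noindent\textbf{Proof.} We apply Theorem 4.1 in $V=D(\A)$, with the bounded operator $\B(\varphi,\psi)=\partial_\nu\varphi|_\Gamma$. Hypothesis $(h_1)$ is inherited from $H$. For $(h_2)$, vanishing Cauchy data imply $\varphi=0$ in $G$, and we conclude as before.

For $(h_3)$, let $\Phi,\Psi$ be as in Proposition 5.1, with $\|\Phi\|+\|\Psi\|=1$. Their $H^2$ norms are $O(k^2)$. Choose a ball $\omega$ with closure in $G$. By (\ref{cp}), applied to $\cosh(sk\sqrt{Z})\Phi$, we have $\|\Phi\|_{L^2(\omega)}\leq e^{Ck}\|\partial_\nu\Phi\|_{L^2(\Gamma)}^\theta$. Proposition 5.1 then gives $\|\partial_\nu\Phi\|_{L^2(\Gamma)}\geq e^{-Ck}$, which implies $(h_3)$. The resulting inequality (\ref{obs}) extends by density to data in $H_0^1(\Omega)^2$, and the assertion follows by duality.\hfill$\square$

\paragraph{Example 3. Cascades of any length.}
Consider $M\geq2$ equations with homogeneous Dirichlet conditions,
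\begin{equation}\label{long}
\partial_ty_1-\Delta y_1=1_\omega u,\qquad\partial_ty_{i+1}-\Delta y_{i+1}=a_i(x)y_i,\quad1\leq i<M.
\end{equation}

\noindent\textbf{Proposition 6.2.} \textit{Let each $a_i$ satisfy $(a_1)$, $(a_2)$ with a region $O_i$, and vanish outside $O_i$. Assume that the sets $\overline{O_i}$ are pairwise disjoint, that each $\Omega\setminus\overline{O_i}$ is connected, and that $\omega\not\subset\overline{O_1}$. Then Theorems 5.2 and 5.3 hold for (\ref{long}).}

\medskip

\noindent\textbf{Proof.} Hypothesis $(h_1)$ holds with $\nu=M-1$. For $(h_2)$, the argument of Theorem 5.2 shows successively that $\varphi_2,\dots,\varphi_M$ vanish in open sets. Then $\varphi_M,\dots,\varphi_1$ vanish in $\Omega$, in this order.

For $(h_3)$ we take the smallest of the exponents $\sigma$ and consider $P\Phi_i=-a_i\Phi_{i+1}$, $P\Phi_M=0$, with $\sum\|\Phi_i\|=1$. Choose balls $\omega_1\subset\omega\setminus\overline{O_1}$ and $\omega_{i+1}\Subset O_i$, and set $e_i=\|\Phi_i\|_{L^2(\omega_i)}$. By (\ref{glob}), $e_i\geq e^{-Ck}$ for some $i$. Since $P\Phi_{i+1}=0$ near $\overline{O_i}$, estimate (\ref{e2}) holds for each pair $(e_i,e_{i+1})$. Thus $e_{i+1}\geq e^{-Ck}$ implies $e_i\geq e^{-C'k}$, and by induction $e_1\geq e^{-C''k}$. The proof of Theorem 5.3 is unchanged.\hfill$\square$

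\medskip

\noindent\textbf{Remark 6.3.} Some smoothness of $a$ across $\partial O$ is necessary for Theorem 3.4. On the line, let $a$ be the characteristic function of $(-1/2,1/2)$. The equation $\sin\zeta=\zeta$ has arbitrarily large complex roots with $|\mathrm{Im}\,\zeta|=O(\log|\zeta|)$. For such a root, $a\sin(\zeta x)$ has zero integral against $e^{\pm i\zeta x}$. Hence $\Phi''+\zeta^2\Phi=-a\sin(\zeta x)$ has a solution supported in $[-1/2,1/2]$, and the analogue of (\ref{main}) fails. This does not disprove null controllability for discontinuous couplings, but our method does not reach them. Nor does it cover a coupling region which separates $\omega$ from $\partial\Omega$.

\section{Appendix}

\paragraph{The spectral inequality.}
For each nonempty open set $\omega\subset\Omega$ there is $C$ such that
\begin{equation}\label{LR}
\|u\|_{L^2(\Omega)}\leq Ce^{Ck}\|u\|_{L^2(\omega)}
\end{equation}
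whenever $u$ is a combination of eigenfunctions of $A$ with eigenvalues at most $k^2$ (see \cite{LR,LZ}). Summing over components, we obtain the same inequality for $\HH$-valued functions.

\paragraph{Propagation of smallness.}
Let $\mathcal{G}\subset\mathbb{R}^{n+1}$ be bounded, connected and open, let $\mathcal{K}\subset\mathcal{G}$ be compact, and let $\mathcal{G}'\subset\mathcal{G}$ be open and nonempty. There are $C$ and $\theta\in(0,1)$ such that every harmonic function $h$ in $\mathcal{G}$ satisfies
\begin{equation}\label{ps}
\sup_{\mathcal{K}}|h|\leq C\|h\|_{L^2(\mathcal{G}')}^\theta\|h\|_{L^2(\mathcal{G})}^{1-\theta}.
\end{equation}
If $\Sigma$ is a nonempty smooth open portion of $\partial\mathcal{G}$, with $\mathcal{G}$ on one side of it, and $h=0$ on $\Sigma$, then also
\begin{equation}\label{cp}
\sup_{\mathcal{K}}|h|\leq C\|\partial_\nu h\|_{L^2(\Sigma)}^\theta\|h\|_{H^2(\mathcal{G})}^{1-\theta}.
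\end{equation}
We refer to \cite{ARRV}. For $\HH$-valued $h$ one applies these inequalities to $\langle h,e\rangle$, $|e|=1$.

\paragraph{Cosine families.}
Under $(h_1)$, $\Cos(s)v$ is the solution of $W''+\A W=0$, $W(0)=v$, $W'(0)=0$. For an even Schwartz function $f$ we set
\begin{equation*}
f[\A]=\frac{1}{2\pi}\int_{\mathbb{R}}\hat f(s)\,\Cos(s)\,ds,\qquad\hat f(s)=\int_{\mathbb{R}}e^{-is\xi}f(\xi)\,d\xi.
\end{equation*}
Then $\|f[\A]\|\leq C\|f\|_{H^{\nu+1}(\mathbb{R})}$ and $\A f[\A]=(\xi^2f)[\A]$. The identity $2\Cos(s)\Cos(s')=\Cos(s+s')+\Cos(s-s')$ gives $(fg)[\A]=f[\A]g[\A]$. By the Weierstrass formula, $e^{-t\A}=(e^{-t\xi^2})[\A]$ is holomorphic for $\mathrm{Re}\,t>0$, and it is bounded for $|\arg t|\leq\pi/4$, $|t|\leq2$. See \cite[Section 3.14]{ABHN}.

\paragraph{Measurable sets of times.}
We use \cite[Theorem 1.1]{WZ} in the following form. Let $-\A$ generate an analytic semigroup in a Hilbert space, let $\B$ be bounded, and suppose that (\ref{obs}) holds with some $C,m>0$. Then for each $T>0$ and each set $E\subset(0,T)$ of positive measure there is $C(E,T)$ such that $\|w(T)\|\leq C(E,T)\int_E\|\B w(t)\|dt$ for all solutions of $w'+\A w=0$.

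\end{document}
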